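\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}{Remark}
\newcommand{\PSPACE}{\textsf{PSPACE}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{On the Complexity of Multistage Stochastic Programs and Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the computational cost of a long horizon in linear optimization under uncertainty. Our test case is a seller who offers one item per stage to a single buyer. The buyer's values are independent across stages, with two equally likely possibilities in each. The mechanism may randomize, and must be truthful and ex-post individually rational. We show that deciding whether a given revenue is achievable is \PSPACE-complete. It follows that multistage stochastic linear programming with decision-independent probabilities is \PSPACE-hard, as Dyer and Stougie conjectured in 2006. Two variables and one fair coin per stage are enough. Finally, with many variables per stage, the problem is \PSPACE-hard to approximate within any constant, even with coefficients in $\{0,\pm1\}$, variables in $[0,1]$, and relatively complete recourse.
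\end{abstract}

\section{Introduction}

A seller will meet the same buyer on each of the next $D$ days, bringing a new item every day. On day $t$ the buyer's value is $L_t$ or $H_t$, according to a fair coin that she sees that morning and the seller never sees. She must never end up paying more than her purchases were worth. How much revenue can the seller make? The input is just $2D$ numbers, nothing is correlated, and lotteries are allowed. One may even hope that the question splits into $D$ separate pricing problems. It does not.

\begin{example}\label{ex}
Let $D=2$, and let both values be uniform on $\{1,2\}$. Separate prices earn $2$ in total. Suppose instead that on the first day the buyer chooses between two deals. She can pay $1$ for the first item and face a price of $2$ tomorrow, or pay $3/2$ and face a price of $1$ tomorrow. Tomorrow's discount is worth exactly $1/2$ to her, so she is willing to take the second deal when her value is high and the first when it is low. Her utility is never negative, and the revenue is $9/4$.
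\end{example}

The gain comes from paying for today's information with a promise about tomorrow. This phenomenon was exhibited by Papadimitriou, Pierrakos, Psomas and Rubinstein~\cite{PPPR}, and examples like the one above are by now standard~\cite{ADH}. The best randomized mechanism solves a linear program with variables for every history of reports~\cite{PPPR}. That program has size exponential in $D$.

It is an instance of \emph{multistage stochastic linear programming}, the basic model of planning under uncertainty, in which decisions alternate with random observations and all constraints are linear. Dyer and Stougie~\cite{DS} showed that two-stage programs are \#\textsf{P}-hard (see also~\cite{HKW}). For many stages they proved \PSPACE-hardness in a nonstandard model, where decisions change the probabilities of later events. They conjectured that the standard model is \PSPACE-hard too, and we know of no earlier proof. The obstacle is convexity. In the usual reductions the decision maker picks the truth values of the existential variables, but in a linear program she can pick one half.

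\subsection*{Our results}

Our main result is that the seller's problem is \PSPACE-complete (Theorems~\ref{thm:hard} and~\ref{thm:member}). It is \PSPACE-hard even to carry out an optimal mechanism against a buyer who bids low every day (Corollary~\ref{cor:run}). We are not aware of any previous hardness result for randomized mechanisms with one buyer and independent stages.

The proof has a feature in common with that of the \textsf{NP}-hardness theorem of~\cite{PPPR}. There, the worth of a promise is an area under a staircase function, incentive constraints compare such areas, and a graph is written into small perturbations of the steps. The staircases are listed in the input, and the hardness needs both correlation and determinism. We have neither. Our staircase is the marginal value \emph{to the seller} of promised utility. The stages themselves build it, with one step for each of exponentially many integers, and a formula is written into small displacements of the steps. Each earlier stage then combines two steps, and takes either the \emph{minimum} or the \emph{average} of their displacements. These two operations evaluate quantifiers. The seller never picks a truth value, so convexity does no harm.

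In Section~\ref{sec:lp} we turn to general programs. The Dyer--Stougie conjecture follows from the main result in a strong form, with only two variables per stage (Theorem~\ref{thm:two}). The numbers in these instances are exponentially large and the gap is exponentially small. This is to be expected, since the seller's problem has a fully polynomial approximation scheme~\cite{MPTZ16,MPTZ19}. With many variables per stage we remove both features: the coefficients are $0$ or $\pm1$, and it is \PSPACE-hard to tell value $1$ from value close to $0$ (Theorem~\ref{thm:approx}). This last proof is separate from the others and uses interactive proofs. Table~\ref{tab:summary} lists the results.

\begin{table}[ht]
\centering
\begin{tabular}{|p{6.4cm}|p{8.4cm}|}
\hline
Setting & Result\\ \hline
$1$ buyer, $D$ independent stages, $2$ equally likely values per stage & Thms~\ref{thm:hard} and~\ref{thm:member}: Deciding the optimal revenue is \PSPACE-complete.\\ \hline
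Multistage linear program, $2$ variables and $1$ coin per stage & Thm~\ref{thm:two}: Deciding the optimal value is \PSPACE-hard.\\ \hline
Multistage linear program, coefficients in $\{0,\pm1\}$, variables in $[0,1]$ & Thm~\ref{thm:approx}: Every constant approximation is \PSPACE-hard.\\ \hline
\end{tabular}
\caption{The results of this paper}\label{tab:summary}
\end{table}

\subsection{Related work}

\paragraph{Dynamic mechanisms}
Using promised utility as a state variable goes back to work on repeated contracts~\cite{SS,TW}. For ex-post individually rational auctions with independent stages, Ashlagi, Daskalakis and Haghpanah~\cite{ADH} and Mirrokni, Paes Leme, Tang and Zuo~\cite{MPTZ16} showed that one number summarizes the history. Lemma~\ref{lem:bets} is a special case of their characterizations, which we prove to keep the paper self-contained. When the buyer learns all her values at once, Daskalakis, Deckelbaum and Tzamos~\cite{DDT} proved \#\textsf{P}-hardness for independent two-valued items.

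\paragraph{Stochastic programming}
Sampling gives good approximations for classes of programs with a fixed number of stages~\cite{SwS}. Shapiro and Nemirovski~\cite{SN} argued from the sample sizes involved that long horizons should be intractable even at moderate accuracy. Theorem~\ref{thm:approx} gives a complexity-theoretic form of their thesis. For convex problems with a scalar state, such as inventory control, Halman et al.~\cite{HKMOS} proved \#\textsf{P}-hardness and gave an approximation scheme.

\paragraph{Games against nature}
With discrete decisions, \PSPACE-hardness is classical~\cite{Pap85}, and Condon et al.~\cite{CFLS} used interactive proofs to extend it to approximation. Storing an assignment in the digits of a sum is also a familiar technique, used for example in subset-sum games~\cite{FJ} and in Markov decision processes with budgets~\cite{HK}. Those problems have discrete choices or non-concave objectives, and ours have neither.

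\section{The mechanism}\label{sec:model}

An instance of \textsc{Many-stage Mechanism} consists of rationals $0\le L_t<H_t$ for $t=1,\dots,D$, and a rational target $\Theta$, all in binary. The values $v_t$ are independent and uniform on $\{L_t,H_t\}$. In stage $t$ the buyer learns $v_t$ and reports one of the two possible values. A \emph{history} is a sequence of at most $D$ reports. We write $hL$ and $hH$ for the two extensions of a history $h$.

A mechanism assigns to each nonempty history $h$ an allocation probability $x(h)\in[0,1]$ and a payment $p(h)\in\mathbb R$, both for the last stage of $h$. The buyer's utility is the sum over the stages of $v_tx-p$. The mechanism is \emph{incentive compatible} (IC) if truthful reporting maximizes her expected utility among all adaptive strategies. It is \emph{ex-post individually rational} (IR) if truthful reporting gives nonnegative utility for every sequence of values. Let $\OPT$ be the largest expected total payment of an IC and IR mechanism. The question is whether $\OPT\ge\Theta$.

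\subsection{Promises as bets}

Define the \emph{cap} and the \emph{rate} of stage $t$ by
\[
c_t=\frac{H_t-L_t}{2},\qquad g_t=\frac{L_t}{H_t-L_t}.
\]
Any $c_t>0$ and $g_t\ge0$ can be obtained, by setting $L_t=2c_tg_t$ and $H_t=2c_t(1+g_t)$.

Imagine a gambler with wealth $w\ge0$. In stage $t$ he stakes an amount $s\le c_t$ on a fair coin, and collects a reward $g_ts$ that is not added to his wealth. He may not stake more than he has. His optimal expected reward is given by $V_D\equiv0$ and
\begin{equation}\label{eq:bellman}
V_{t-1}(w)=\max_{0\le s\le\min\{c_t,w\}}\Big\{g_ts+\frac{V_t(w+s)+V_t(w-s)}2\Big\}.
\end{equation}
By induction, each $V_t$ is concave, nondecreasing and piecewise linear on $[0,\infty)$.

\begin{lem}\label{lem:bets}
We have
\[
\OPT=\sum_{t=1}^D\frac{H_t}2+\max_{w\ge0}\big(V_0(w)-w\big).
\]
In every optimal mechanism, the buyer's expected utility is a maximizer $w$ of this expression.
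\end{lem}

\begin{proof}
Given a mechanism, let $w(h)$ be the expected utility, over all $D$ stages, of a truthful buyer whose values begin with $h$. Then $w(h)$ is the average of $w(hL)$ and $w(hH)$. The IR constraint says that $w\ge0$ on complete histories, and hence on all histories. Conversely, take any $x$ and any $w$ with this averaging property. Some payment rule induces $w$: charge $x$ times the report in each stage, and refund $w$ at the end.

Suppose that after $h$ the buyer has value $v$ in stage $t$, reports $\hat v$, and is truthful in all other stages. By independence, her expected utility is $w(h\hat v)+(v-\hat v)x(h\hat v)$. Put $s(h)=(w(hH)-w(hL))/2$. No such deviation is profitable if and only if
\begin{equation}\label{eq:ic}
x(hL)\le s(h)/c_t\le x(hH)\qquad\text{for all }h.
\end{equation}
Given the past reports, the utility still to be collected does not depend on the past true values. So, by backward induction, \eqref{eq:ic} is equivalent to IC.

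Revenue is expected welfare minus $w(\emptyset)$. For a fixed $w$, constraint \eqref{eq:ic} is feasible exactly when $0\le s(h)\le c_t$, and welfare is maximized by $x(hH)=1$ and $x(hL)=s(h)/c_t$. The expected welfare of stage $t$ after $h$ is then $H_t/2+g_ts(h)$. Since $w(hH)=w(h)+s(h)$ and $w(hL)=w(h)-s(h)$, what remains is the gambler's problem with initial wealth $w(\emptyset)$.
\end{proof}

\begin{remark}
We stated IR in expectation over the allocation lotteries. Requiring it for every outcome of the lotteries does not change $\OPT$: charge the reported value whenever the item is awarded, and refund $w$ at the end. Nor does it help to let later stages depend on earlier lotteries, because averaging over them preserves IC, IR and revenue.
\end{remark}

\section{Optimal mechanisms are \PSPACE-hard}\label{sec:hard}

\begin{thm}\label{thm:hard}
\textsc{Many-stage Mechanism} is \PSPACE-hard under polynomial-time many-one reductions.
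\end{thm}

\subsection{Outline}

We start from a quantified formula $\Phi=Q_1\xi_1\cdots Q_r\xi_r\,\varphi$, where $\xi_i\in\{-1,1\}$ and $\varphi$ is a conjunction of $m$ clauses. Each clause has three distinct variables, and each variable occurs somewhere. Deciding such formulas is \PSPACE-complete~\cite{SM}.

For a complete assignment, let $\val(\xi_1,\dots,\xi_r)$ be the number of violated clauses. For a shorter prefix, let $\val$ be the minimum of the values of its two extensions if the next variable is existential, and their average if it is universal. Write $\val(\Phi)$ for the value of the empty prefix. Then $\val(\Phi)=0$ if $\Phi$ is true, and $\val(\Phi)\ge2^{-r}$ if it is false.

The instance has three parts, which we describe from last to first. The last stage creates a single kink in the gambler's value function, far from zero wealth. The stages before it spread this kink into $N$ kinks, one near each of $N$ consecutive integers. The kink that corresponds to an assignment is displaced in proportion to the number of clauses it violates.

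The first $r$ stages are the quantifiers. In an existential stage the rate is so high that the gambler always stakes the cap, and we will see that this takes the minimum of two displacements. In a universal stage the rate leaves him indifferent to small changes in his stake. He can then move slack from one outcome of the coin to the other, and this takes the average.

\subsection{Construction}

Let $N=2^{3m+1}$ and $\epsilon=1/(m+1)$. Let $\tau_\ell(\xi)\in\{0,1,2,3\}$ be the number of true literals in clause $\ell$. We encode the assignment $\xi$ by the integer
\[
n(\xi)=2\sum_{\ell=1}^m8^{\ell-1}\big(4-\tau_\ell(\xi)\big).
\]
Number the binary digits from $0$. The digits in positions $3\ell-2$, $3\ell-1$ and $3\ell$ hold the number $4-\tau_\ell(\xi)\in\{1,2,3,4\}$. Therefore $1\le n(\xi)\le N-1$, and digit $3\ell$ is $1$ exactly when clause $\ell$ is violated. Call positions $3,6,\dots,3m$ \emph{flagged}.

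The quantity $2(4-\tau_\ell)$ equals $5$ plus a signed sum of the three variables of clause $\ell$. Hence
\[
n(\xi)=\bar n+\sum_{i=1}^r\xi_id_i,\qquad \bar n=5\sum_{\ell=1}^m8^{\ell-1}.
\]
Each $d_i$ is a nonempty signed sum of distinct powers of $8$, so it is a nonzero integer. Also $1\le\bar n\le N-1$.

For $0\le j\le3m$, let $b_j=(2^j+\epsilon)/2$ if $j$ is flagged and $b_j=2^j/2$ otherwise. Set
\[
B=\sum_{j=0}^{3m}b_j,\qquad \eta=\frac1{2^rN},\qquad \sigma=\frac{\bar n}N+\frac\eta2,\qquad \lambda=\frac1{1-\sigma}.
\]
Note that $0<\sigma<1$. There are $D=r+3m+2$ stages. Stage $t$ has cap $c_t$ and rate $g_t=\lambda\gamma_t$, as given in Table~\ref{tab:stages}, where $S=c_1+\dots+c_{D-1}$. All these numbers can be computed in polynomial time.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Stage & $c_t$ & $\gamma_t$\\ \hline
$t\le r$, with $\xi_t$ existential & $|d_t|$ & $1$\\ \hline
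$t\le r$, with $\xi_t$ universal & $|d_t|+1$ & $|d_t|/N$\\ \hline
$t=r+1+j$, with $0\le j\le3m$ & $b_j$ & $1$\\ \hline
$t=D$ & $S+B$ & $1$\\ \hline
\end{tabular}
\caption{Caps and unscaled rates}\label{tab:stages}
\end{table}

\subsection{Far from bankruptcy}

For a function $C$ on the real line, let
\[
\T_{c,\gamma}C(u)=\min_{0\le s\le c}\Big\{\frac{C(u+s)+C(u-s)}2-\gamma s\Big\}.
\]
Call $C$ \emph{admissible} if it is convex, nondecreasing and $1$-Lipschitz. The operator preserves admissibility. If $C$ is admissible and $\gamma=1$, the expression in braces decreases with $s$, so
\begin{equation}\label{eq:forced}
\T_{c,1}C(u)=\frac{C(u+c)+C(u-c)}2-c.
\end{equation}
Write $y^+=\max\{y,0\}$. Define the admissible functions $C_{D-1}(u)=(u-B)^+$ and $C_{t-1}=\T_{c_t,\gamma_t}C_t$ for $t=D-1,\dots,1$.

\begin{claim}\label{cl:wall}
For $u\ge0$ we have $V_0(S+u)-(S+u)=\lambda\sigma S-\lambda\big(C_0(u)-\sigma u\big)$.
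\end{claim}

\begin{proof}
We show by backward induction that
\[
V_t(w)=\lambda\big(w-C_t(w-S)\big)\qquad\text{whenever }w\ge c_{t+1}+\dots+c_{D-1}.
\]
For $t=D-1$ both sides equal $\lambda\min\{w,S+B\}$. Now let $w\ge c_t+\dots+c_{D-1}$. The constraint $s\le w$ in \eqref{eq:bellman} is then redundant, and the hypothesis applies at $w\pm s$. Substituting it into \eqref{eq:bellman} gives the identity for $t-1$. The claim is the case $t=0$, since $\lambda-1=\lambda\sigma$.
\end{proof}

\subsection{The staircase}

The slope of each $C_t$ is a staircase. The next definition says that the step of height $n/N$ extends a distance $a$ beyond the integer $n$, and that the slope then rises by a definite amount.

\begin{definition}
Let $n$ be an integer, $a\in[0,1)$ and $\mu>0$. A function $C$ \emph{displays $a$ at $n$ with margin $\mu$} if $F(u)=C(u)-nu/N$ satisfies:
\begin{enumerate}
\item[(i)] every point of $[n,n+a]$ minimizes $F$ over $\mathbb R$; and
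\item[(ii)] $F(u)\ge F(n)+\mu(u-n-a)$ for all $u\in\mathbb R$.
\end{enumerate}
\end{definition}

A margin can always be replaced by a smaller positive one. For $0\le i<N$, let $a(i)$ be $\epsilon$ times the number of flagged digits of $i$ that equal $1$. Thus $0\le a(i)<1$ and $a(n(\xi))=\epsilon\,\val(\xi)$.

\begin{claim}\label{cl:stairs}
We have
\begin{equation}\label{eq:stairs}
C_r(u)=\frac1N\sum_{i=0}^{N-1}\big(u-i-a(i)\big)^+-B.
\end{equation}
For $1\le n\le N-1$, the function $C_r$ displays $a(n)$ at $n$ with margin $1/N$.
\end{claim}

\begin{proof}
By \eqref{eq:forced}, $C_r(u)+B$ is the average of $(u-B+\sum_j\pm b_j)^+$ over all $N$ choices of signs. Identify a choice with the integer $i$ whose digit $j$ is $1$ when $b_j$ has a minus sign. Then $B-\sum_j\pm b_j=i+a(i)$, which proves \eqref{eq:stairs}.

The kinks $i+a(i)$ with $i<n$ lie to the left of $n$, and the next kink is at $n+a(n)$. So the slope of $C_r$ is at most $n/N$ to the left of $n$, exactly $n/N$ between $n$ and $n+a(n)$, and at least $(n+1)/N$ afterwards.
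\end{proof}

\subsection{The quantifiers}

\begin{claim}\label{cl:gates}
Let $d\ge1$ be an integer. Suppose that an admissible $C$ displays $a_+$ at $n+d$ and $a_-$ at $n-d$, both with margin $\mu$. Then:
\begin{enumerate}
\item[(a)] $\T_{d,1}C$ displays $\min\{a_+,a_-\}$ at $n$ with margin $\mu/2$;
\item[(b)] $\T_{d+1,\,d/N}C$ displays $(a_++a_-)/2$ at $n$ with margin $\mu$.
\end{enumerate}
In both cases, the minimum that defines the new function at $u=n$ is attained at $s=d$.
\end{claim}

\begin{proof}
Define
\[
G_\pm(y)=C(n\pm d+y)-C(n\pm d)-\frac{n\pm d}{N}\,y.
\]
By hypothesis, $G_\pm\ge0$ everywhere, $G_\pm=0$ on $[0,a_\pm]$, and $G_\pm(y)\ge\mu(y-a_\pm)$ for all $y$.

Given $u$ and $s$, put $y_\pm=(u\pm s)-(n\pm d)$, so that $y_++y_-=2(u-n)$. Since $(n+d)(u+s)+(n-d)(u-s)=2(nu+ds)$, we have
\begin{equation}\label{eq:split}
\frac{C(u+s)+C(u-s)}2-\frac{nu}N-\frac{ds}N=\kappa+\frac{G_+(y_+)+G_-(y_-)}2,
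\end{equation}
where $\kappa$ does not depend on $u$ or $s$.

(a) By \eqref{eq:forced} the minimum is at $s=d$, where $y_+=y_-=u-n$. So, up to a constant, $\T_{d,1}C(u)-nu/N$ equals
\[
\frac{G_+(u-n)+G_-(u-n)}2.
\]
This is nonnegative, and it vanishes when $0\le u-n\le\min\{a_+,a_-\}$. Keeping only the term with the smaller $a_\pm$ shows that it is at least $\frac\mu2(u-n-\min\{a_+,a_-\})$.

(b) Here $\T_{d+1,\,d/N}C(u)-nu/N$ is the minimum of \eqref{eq:split} over $s\in[0,d+1]$. Let $a=(a_++a_-)/2$. For every $s$, the right side of \eqref{eq:split} is at least $\kappa$, and also at least $\kappa+\mu(u-n-a)$. For $\theta\in[0,1]$, take
\[
u=n+\theta a,\qquad s=d+\theta(a_+-a_-)/2.
\]
Then $s\in[0,d+1]$ and $y_\pm=\theta a_\pm$, so \eqref{eq:split} equals $\kappa$. This proves (i) and (ii). The case $\theta=0$ proves the last assertion.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
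For every $t\le r$ and every prefix $\xi_1,\dots,\xi_t$, the function $C_t$ displays $\epsilon\,\val(\xi_1,\dots,\xi_t)$ at $\bar n+\sum_{i\le t}\xi_id_i$, with margin $2^{t-r}/N$. Indeed, this is Claim~\ref{cl:stairs} for $t=r$, and Claim~\ref{cl:gates} with $d=|d_t|$ takes us from $t$ to $t-1$. In particular, $C_0$ displays $\epsilon\,\val(\Phi)$ at $\bar n$ with margin $\eta$.

Let $u^*=\bar n+\epsilon\,\val(\Phi)$ and $F(u)=C_0(u)-\bar nu/N$. Then $C_0(u)-\sigma u=F(u)-\eta u/2$. By (i), this is larger at every $u<u^*$ than at $u^*$. By (ii), it is larger at every $u>u^*$ as well. Its minimum value is therefore
\[
F(\bar n)-\frac\eta2u^*=C_0(\bar n)-\sigma\bar n-\frac{\eta\epsilon}2\,\val(\Phi).
\]
By Claim~\ref{cl:wall}, $S+u^*$ is the unique maximizer of $V_0(w)-w$ on $[S,\infty)$. Since $u^*>0$ and $V_0$ is concave, it is the unique maximizer on $[0,\infty)$. Lemma~\ref{lem:bets} now gives
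\[
\OPT=\Theta_0+\frac{\lambda\eta\epsilon}2\,\val(\Phi),\qquad\text{where}\qquad
\Theta_0=\sum_{t=1}^D\frac{H_t}2+\lambda\sigma S-\lambda\big(C_0(\bar n)-\sigma\bar n\big).
\]
Appendix~\ref{app} computes $C_0(\bar n)$, and hence $\Theta_0$, in polynomial time. Set $\Theta=\Theta_0+\lambda\eta\epsilon\,2^{-r-1}$. Then $\OPT\ge\Theta$ if and only if $\Phi$ is false. As \PSPACE{} is closed under complement, the theorem follows.
\end{proof}

The seller cannot avoid this difficulty by computing only the part of the mechanism that is actually used.

\begin{cor}\label{cor:run}
Given an instance, it is \PSPACE-hard to output the allocations and payments of some optimal mechanism on the reports $L_1,\dots,L_D$.
\end{cor}

\begin{proof}
In our instances every $L_t$ is positive. The proof of Lemma~\ref{lem:bets} then shows that every optimal mechanism has $s(h)=c_tx(hL)$. Let $x_t,p_t$ be its outputs on the all-low reports. The buyer's final utility on these reports is $\sum_t(L_tx_t-p_t)$, and it also equals $w(\emptyset)-\sum_tc_tx_t$. The outputs thus determine $w(\emptyset)=S+\bar n+\epsilon\,\val(\Phi)$. Polynomially many bits of them suffice to decide $\Phi$.
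\end{proof}

\section{Polynomial space suffices}

\begin{thm}\label{thm:member}
\textsc{Many-stage Mechanism} is in \PSPACE.
\end{thm}

\begin{proof}
Let $M$ be a common denominator of the caps and the rates, and let $\Lambda_t$ be the set of integer multiples of $2^{t-D}/M$. We count $0$ as a breakpoint of each $V_t$. We claim that all breakpoints of $V_t$ lie in $\Lambda_t$. This is clear for $t=D$.

Assume it for $t$. The maximand in \eqref{eq:bellman} is a concave function of $(w,s)$. It is affine on each cell into which its domain is cut by the lines $w\pm s=b$, where $b$ ranges over the breakpoints of $V_t$. At a vertex of a cell, $w$ has the form $b$, $b\pm c_t$ or $(b+b')/2$, so $w\in\Lambda_{t-1}$. The polyhedron below the graph of $V_{t-1}$ is the projection of the polyhedron below the graph of the maximand. Each of its vertices is therefore the projection of a vertex, which proves the claim.

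The function $V_0$ is constant for $w\ge\sum_tc_t$. So $V_0(w)-w$ has a maximizer in $\Lambda_0\cap[0,\sum_tc_t]$. If $w\in\Lambda_0$, the maximum in \eqref{eq:bellman} is attained at an endpoint, or at a point where $w+s$ or $w-s$ is a breakpoint. In either case $s\in\Lambda_0$.

We can thus evaluate \eqref{eq:bellman} by depth-first recursion, trying every stake in $\Lambda_0\cap[0,\min\{c_t,w\}]$ in turn. The depth is $D$. The wealth never exceeds $2\sum_tc_t$, and all values are multiples of $4^{-D}/M^2$. Each level therefore stores polynomially many bits.
\end{proof}

\section{Multistage linear programs: Few variables, many variables}\label{sec:lp}

A \emph{multistage stochastic linear program} has the form
\[
\max\ \E\sum_{t=0}^{D}\alpha_t\cdot y_t
\qquad\text{subject to}\qquad A_0y_0\le e_0,\qquad A_ty_t+A'_ty_{t-1}\le e_t(\omega_t)\quad(1\le t\le D).
\]
The $\omega_t$ are independent vectors of fair bits, and each $e_t$ is an affine map. The decision $y_t$ may depend only on $\omega_1,\dots,\omega_t$, and the constraints must hold for every outcome. The input lists the data of each stage. Only the right-hand sides are random, and decisions have no effect on probabilities. Hardness here thus carries over to the more general standard models.

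The program has \emph{relatively complete recourse} if decisions that are feasible up to some stage can always be extended to the next stage, whatever its coins show.

\subsection{Two variables per stage}

\begin{thm}\label{thm:two}
Deciding whether the value of a multistage stochastic linear program reaches a given target is \PSPACE-hard. This holds with two variables per stage, one random bit per stage, and relatively complete recourse.
\end{thm}

\begin{proof}
Take an instance of \textsc{Many-stage Mechanism}. For $0\le t<D$, use variables $w_t$ and $s_t$ with $0\le s_t\le c_{t+1}$ and $s_t\le w_t$. For $1\le t<D$, add the constraints
\[
w_t\le w_{t-1}+s_{t-1},\qquad w_t\le w_{t-1}-s_{t-1}+2c_t\omega_t.
\]
The objective is to maximize $-w_0+\E\sum_tg_{t+1}s_t$.

Since $0\le s_{t-1}\le c_t$, the first constraint is the stronger one when $\omega_t=1$, and the second is stronger when $\omega_t=0$. So this is the gambler's problem with the added option of discarding wealth. The option is useless, because each $V_t$ is nondecreasing. By Lemma~\ref{lem:bets} the value is $\OPT-\sum_tH_t/2$, and Theorem~\ref{thm:hard} applies. The choice $w_t=s_t=0$ extends any feasible past.
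\end{proof}

\subsection{Many variables: Approximation is hard}

\begin{thm}\label{thm:approx}
Fix $\delta\in(0,1)$. It is \PSPACE-hard to distinguish multistage stochastic linear programs of value $1$ from those of value at most $\delta$. This holds when all coefficients and right-hand sides are in $\{0,\pm1\}$, all variables and the objective lie in $[0,1]$, and recourse is relatively complete.
\end{thm}

Here too one stage makes a promise that the next stage must honor. The promises are now the claims of a prover. We use Shen's version~\cite{Shen} of Shamir's protocol~\cite{Shamir}; see also~\cite[Section~8.3]{AB}.

\begin{fact}\label{fact}
Let $\Phi$ be a quantified CNF formula with $r$ variables, each occurring at most three times, and let $\mathbb F$ be a finite field. There are $R=O(r^2)$ and $\mathbb F$-valued functions $J_1,\dots,J_R,P$, computable in polynomial time from $\Phi$ and their arguments, that define the following game.

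The current \emph{claim} is initially $1$. In round $t$ the prover must name a polynomial $q\in\mathbb F[X]$ of degree at most $3$ such that $J_t(q;\rho_1,\dots,\rho_{t-1})$ equals the claim. Otherwise he loses. Then $\rho_t\in\mathbb F$ is drawn uniformly and publicly, and the claim becomes $q(\rho_t)$. He wins if the final claim equals $P(\rho_1,\dots,\rho_R)$.

His optimal winning probability is $1$ if $\Phi$ is true, and at most $3R/|\mathbb F|$ if $\Phi$ is false.
\end{fact}

The degree bound holds because, in Shen's protocol, the innermost linearization rounds have degree at most the number of occurrences of a variable, and all other rounds have degree at most $2$.

Formulas with three occurrences per variable remain \PSPACE-hard. To see this, replace the occurrences of a variable $z$ by new, innermost existential variables $z_1,\dots,z_k$, and add the implications $z\to z_1\to\dots\to z_k\to z$.

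\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $|\mathbb F|$ be the least power of $2$ that is at least $3R/\delta$. Then each $\rho_t$ is a vector of fair bits, and the prover has only polynomially many possible messages, namely $|\mathbb F|^4$.

Build a layered graph. Layer $0$ is a source, layer $R+1$ is a sink, and each layer in between has a vertex for every message. Consecutive layers are completely joined. Call an edge from $q'$ in layer $t$ to $q$ in layer $t+1$ \emph{open} if
\[
J_{t+1}(q;\rho_1,\dots,\rho_t)=q'(\rho_t).
\]
For $t=0$, read the right side as $1$. For $t=R$, read the left side as $P(\rho_1,\dots,\rho_R)$. Whether an edge leaving layer $t$ is open is decided by a polynomial-size circuit of the bits of $\rho_1,\dots,\rho_t$.

Stage $t$ of the program, for $0\le t\le R$, has three groups of variables, all in $[0,1]$.
\begin{itemize}
\item \textbf{Coins.} There is a variable for each bit of $\rho_1,\dots,\rho_t$. Those of $\rho_t$ are set equal to the random right-hand side, and the others to their copies in stage $t-1$.
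\item \textbf{Gates.} There is a variable for each gate of the circuits for the edges leaving layer $t$. Negation is $z=1-z'$. Conjunction is $z\le z'$, $z\le z''$ and $z\ge z'+z''-1$. These constraints force every gate to its correct Boolean value.
\item \textbf{Flow.} Each edge leaving layer $t$ carries a flow that is at most the output of its circuit. The flow out of each vertex is at most the flow into it, which is taken to be $1$ at the source.
\end{itemize}
The objective is the flow into the sink. Setting the new flows to zero extends any feasible past, so recourse is relatively complete. It remains to show that the value of the program equals the prover's optimal winning probability.

A deterministic strategy of the prover gives a feasible solution with the same value: send one unit of flow along his messages, until he wins or loses.

Conversely, for $q$ in layer $t$, let $\pi_t(q)$ be his optimal winning probability just after he legally names $q$ in round $t$. It is a function of $\rho_1,\dots,\rho_{t-1}$. Let $\pi_{R+1}=1$ at the sink, and let $\pi_0$ be the value of the game. Then
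\[
\pi_t(q')=\E_{\rho_t}\Big[\max_{q:\ (q',q)\text{ open}}\pi_{t+1}(q)\Big],
\]
where an empty maximum is $0$ and there is no expectation for $t=0$. Given a feasible solution, let $f_t(q)$ be the flow into vertex $q$ of layer $t$. The flow constraints give
\[
\sum_qf_{t+1}(q)\,\pi_{t+1}(q)\le\sum_{q'}f_t(q')\max_{q:\ (q',q)\text{ open}}\pi_{t+1}(q).
\]
The inflow $f_t$ is chosen before $\rho_t$ is drawn. Taking expectations therefore shows that $\E\sum_qf_t(q)\pi_t(q)$ is nonincreasing in $t$. At $t=0$ this quantity is the value of the game, and at $t=R+1$ it is the objective. Fact~\ref{fact} completes the proof.
\end{proof}

\section{Discussion and Future Work}

With enough stages, a linear program can evaluate quantifiers while carrying a single number as its state. In a dynamic auction that number is the utility promised to the buyer. Independence and randomization each make the two-stage problem of~\cite{PPPR} tractable, but together they do not make the many-stage problem tractable.

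Several questions remain. Our stages have very different distributions: is the auction still hard when they are identically distributed? Our upper bound covers two equally likely values per stage. For general supports, does the optimal revenue still have polynomially many bits? Finally, a general multistage linear program can be solved in exponential time by writing out its scenario tree. We do not know whether the exact problem is in \PSPACE{} or is harder still.

\appendix
\section{\PSPACE-hardness: Computing the target}\label{app}

\begin{claim}
The number $C_0(\bar n)$ can be computed from $\Phi$ in polynomial time.
\end{claim}

\begin{proof}
Apply the last assertion of Claim~\ref{cl:gates} at every prefix of an assignment. For uniformly random $\xi$, this gives
\[
C_0(\bar n)=\E\,C_r(n(\xi))-\sum_{t=1}^r\gamma_t|d_t|.
\]
By \eqref{eq:stairs}, for an integer $1\le n\le N-1$,
\[
C_r(n)=\frac1N\Big(\frac{n(n+1)}2-\epsilon\sum_{\ell=1}^mK_\ell(n)\Big)-B,
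\]
where $K_\ell(n)$ counts the integers $0\le i<n$ whose digit $3\ell$ is $1$. That digit has period $2\cdot8^\ell$, and it equals $1$ on the second half of each period. If $n_\ell$ is the remainder of $n$ modulo $2\cdot8^\ell$, then
\[
K_\ell(n)=\frac{n-n_\ell}2+(n_\ell-8^\ell)^+.
\]

Now let $n=n(\xi)$. Then $n_\ell=2\sum_{j\le\ell}8^{j-1}(4-\tau_j(\xi))$, which is an affine function of $\xi$; in particular $n_0=0$. If clause $\ell$ is violated, then $n_\ell=8^\ell+n_{\ell-1}$. Otherwise $n_\ell<8^\ell$. So $(n_\ell-8^\ell)^+$ equals $n_{\ell-1}$ times the indicator that clause $\ell$ is violated, and this indicator is a cubic polynomial in $\xi$.

It follows that $C_r(n(\xi))$ is a polynomial in $\xi$ of degree at most $4$, which we can expand in polynomial time. Its expectation is its constant term after substituting $\xi_i^2=1$.
\end{proof}

\end{document}
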